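\documentclass[11pt, a4paper, leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate,1]{label=(\arabic*)}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}\newcommand{\PP}{\mathbb P}\newcommand{\BB}{\mathbb B}
\newcommand{\eps}{\epsilon}\newcommand{\Knum}{\mathrm K_{\mathrm{num}}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
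\DeclareMathOperator{\Db}{D^b}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Coh}{Coh}\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\dist}{dist}

\title{Conifold points for simply connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that on every simply connected smooth projective variety of dimension at least two, the canonical component of the stability manifold has a boundary point at which the structure sheaf becomes massless and no other stable object does. For Calabi--Yau manifolds of any dimension this gives the conifold point predicted by mirror symmetry, and its monodromy is the spherical twist in the structure sheaf.
\end{abstract}

\maketitle

Every smooth projective variety $X$ carries Bridgeland stability conditions, by a theorem of Li \cite{Li26}; Cheng \cite{Che26a} gave a second proof of the key case of projective space. These stability conditions lie in a canonical connected component $\Stab^\dagger(X)$ of the numerical stability manifold \cite{LLL26,Che26b}. They are constructed near the large volume limit, and little is known in general about the rest of the component.

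For a simply connected Calabi--Yau manifold, mirror symmetry predicts a second degeneration, the \emph{conifold point}, at which the mass of $\cO_X$ vanishes. According to a conjecture of Kontsevich, the monodromy around it is the spherical twist in $\cO_X$; see \cite{Hor99,ST01}. The main theorem of this paper constructs such a point on every simply connected variety.

\begin{theorem}\label{main}
Let $X$ be a simply connected smooth projective variety of dimension $n\geq 2$. There are homomorphisms $Z_0\colon \Knum(X)\to\CC$ and $\ell\colon\Knum(X)\to\RR$, with $Z_0(\cO_X)=0$ and $\ell(\cO_X)=1$, such that the following holds. For every $R>0$ there are $\rho,C>0$ and a continuous family
\[
\sigma_{t,\vartheta}\in\Stab^\dagger(X),\qquad 0<t<\rho,\quad |\vartheta|\leq R,
\]
with central charge $Z_0+te^{i\pi\vartheta}\ell$, for which
\begin{enumerate}
\item $\cO_X$ is stable of phase $\vartheta$;
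\item every stable object $E$ that is not a shift of $\cO_X$ satisfies $\|[E]\|\leq C|Z_0(E)|$.
\end{enumerate}
Moreover, $Z_0$ is the central charge of a stability condition on $\Db(X)/\langle\cO_X\rangle$.
\end{theorem}

\begin{corollary}\label{cor}
Let $X$ be a smooth projective variety of dimension $n\geq2$.
\begin{enumerate}
\item If $X$ is simply connected, $K_X\simeq\cO_X$, and $H^i(\cO_X)=0$ for $0<i<n$, then the spherical twist in $\cO_X$ preserves $\Stab^\dagger(X)$. If $X$ is hyperk\"ahler, so does the $\PP$-twist in $\cO_X$.
\item If $\pi_1(X)$ is finite, then $X$ has a non-geometric stability condition.
\item If $X$ is simply connected and $\cO_X$ is exceptional, then $\cO_X^\perp$ has a stability condition.
\end{enumerate}
\end{corollary}

The model for these statements is Bridgeland's description of the boundary of the geometric chamber of a K3 surface \cite{Bri08}; see \cite{BM11} for the local projective plane and \cite{BPPW22} for a general theory of massless objects. For hypersurfaces, another special point, the Gepner point, is constructed in \cite{OAI26a,ALT26}. Stability manifolds can be disconnected \cite{OY26}, so part (1) is not formal. Part (2) answers, for finite fundamental groups, a question of Fu--Li--Zhao \cite{FLZ22}. Some hypothesis is necessary, since they show that all numerical stability conditions are geometric when the Albanese morphism is finite.

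On a K3 surface, the position of $\cO_X$ among the stable classes is read off from the Mukai pairing. In higher dimension we argue in three steps. First, we \emph{differentiate} Li's stability conditions, which lowers the degree of the central charge by one and leads to tilt stability after $n-2$ steps. Second, we show that a tilt-bounded sheaf whose first two Chern classes are small compared with its rank has many sections. This is where $\pi_1(X)=1$ is essential. Third, we use this to separate $\cO_X$ from the other stable objects by a linear form, and carry the separation back to $\Stab^\dagger(X)$.

\begin{remark}
The first step builds on Li's use of nested hearts and interlacing polynomials \cite{Li25,Li26}. For threefolds, Li's construction was compared with tilt stability in \cite{CF26}, and stability conditions modulo subvarieties of high codimension appear in \cite{MP14}. The inequalities for $\ch_3$ of \cite{LLPZ26,OAI26b} are related to the second step, but we do not use them. We do not claim that the central charges in Theorem~\ref{main} are periods of a mirror family.
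\end{remark}

We work over $\CC$. All stability conditions satisfy the support property, as in \cite[Appendix~A]{BMS16}. We write $m(E)$ for the mass, $\hom=\dim\Hom$, and $\dist(\sigma,\tau)=\sup_E|\phi^\pm_\sigma(E)-\phi^\pm_\tau(E)|$. The letters $C,c$ denote positive constants that may change from line to line but never depend on the object under consideration. We use the following standard facts.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} Stability is an open condition, and two stability conditions with the same central charge and $\dist<1$ coincide. Lifts of paths of central charges are unique and, when they exist, depend continuously on the path and the starting point. The masses of two stability conditions in one component are comparable \cite{Bri07}.
\item\label{S2} Let $Q$ be a quadratic form that is nonnegative on $\sigma$-stable objects and negative definite on $\ker Z_t$ along a path starting at $Z_\sigma$. Then the path lifts, and $Q\geq0$ on all semistable objects along it \cite[Proposition~A.5 and Lemma~A.6]{BMS16}.
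\item\label{S3} Along a path with constant $\Im Z$, the categories $\cP(0,1]$ and $\cP(1)$ are constant. Along a differentiable path, the functions $\phi^\pm(E)$ are $C$-Lipschitz if $|\dot Z|\leq\pi C|Z|$ on stable objects, and nondecreasing if $\Im(\dot Z/Z)\geq0$ on stable objects. (Apply openness to a stable subobject of the first HN factor and a stable quotient of the last.)
\item\label{S4} If $\mathcal S$ is a Serre subcategory of a bounded heart $\cA\subset\cD$, then the t-structure descends to $\cD/\langle\mathcal S\rangle$, with heart $\cA/\mathcal S$ \cite[Proposition~2.20]{AGH19}.
\item\label{S5} Every $\sigma\in\Stab^\dagger(X)$ has a mass-Hom bound $\hom(A,E)\leq C_A\,m(E)$, and such a bound implies the support property for $\Knum(X)$ \cite[Theorem~1.3]{LLL26}, \cite[Theorem~A]{Che26b}. In particular, deforming $\sigma$ with respect to a quotient of $\Knum(X)$ does not leave $\Stab^\dagger(X)$.
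\end{enumerate}

\section*{Proof of Theorem~\ref{main}}

We first fix some notation. Choose an embedding $\iota\colon X\hookrightarrow\PP^N$ with hyperplane class $H$, and a twist $L=K_X(j)$ that is globally generated. Put $V_k=\RR[H]/(H^{k+1})$, and for $\alpha\in H^{2i}(X,\RR)$ put $\overline\alpha=\frac{H^{n-i}\alpha}{H^n}H^i\in V_n$. With $\Theta=(1+\ch L)\td_X$, define
\[
v(E)=\sum_i v_i(E)H^i\coloneqq\overline{\ch(E)\Theta}\big/\overline\Theta .
\]
Up to a fixed unit, this records the Hilbert polynomial of $E\oplus(E\otimes L)$. The degree one part of $\Theta$ is $jH$, so $v_i=H^{n-i}\ch_i/H^n$ for $i\leq2$. We have $v(E(1))=(1+D)v(E)$, where $D$ is multiplication by $e^H-1$.

Let $\cD_k$ be the quotient of $\Db(X)$ by the objects supported in codimension $>k$. Stability conditions on $\cD_k$ are taken with respect to $v\colon \mathrm K_0(\cD_k)\to V_k$. Let $\cT_k\subset\cD_k$ consist of the objects supported in codimension $k$, so that $\cD_{k-1}=\cD_k/\cT_k$. It is generated by the residue fields $\kappa(\xi)$ of the points $\xi$ of codimension $k$, and morphisms to or from $\kappa(\xi)$ are computed over $\cO_{X,\xi}$. We call a stability condition on $\cD_k$ \emph{geometric} if all $\kappa(\xi)$ are stable of phase $1$. By local duality,
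\begin{equation}\label{amplitude}
\begin{gathered}
\text{if }\Hom^{<0}(E,\kappa(\xi))=0=\Hom^{\leq0}(\kappa(\xi),E),\\
\text{then $E_\xi$ is a complex of free modules in degrees $[1-k,0]$.}
\end{gathered}
\end{equation}

\subsection*{Differentiating a stability condition}

The first two lemmas apply both to $\cD_k$ and to $\Db(X)$ with the lattice $\Knum(X)$.

\begin{lemma}\label{ray}
Let $M$ be a globally generated line bundle acting on the lattice, and assume $\dist(\sigma,\sigma\otimes M)<1$. Put $W(E)=Z(E\otimes M)-Z(E)$ and $Q=\Im(\overline ZW)$. Then $\phi^-(E\otimes M)\geq\phi^-(E)$ for all $E$, and the ray $Z_\lambda=Z+\lambda W$, $\lambda\geq0$, lifts to a path $\sigma_\lambda$. We have $Q\geq0$ on $\sigma_\lambda$-stable objects, and the functions $\phi^\pm(E)$ are nondecreasing in $\lambda$.
\end{lemma}

\begin{proof}
By the Koszul complex, $E\otimes M$ is an iterated extension of copies of $E\otimes M^{-i}[i]$ with $i\geq0$. This gives the first claim. Hence $\cP(\phi)\otimes M\subset\cP[\phi,\phi+1)$, so $Q\geq0$ on $\sigma$-semistable objects.

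Let $Q_0=C|Z|^2-\|\cdot\|^2$ be a support form for $\sigma$. For $\lambda\in\CC$, on $\ker Z_\lambda$ we have
\[
Q+tQ_0=(\Im\lambda+tC|\lambda|^2)|W|^2-t\|\cdot\|^2 .
\]
If $\Im\lambda<0$, this is negative definite along the segment $[0,\lambda]$ for all small $t>0$. By \ref{S2} we obtain a continuous family $\sigma_\lambda$ over the lower half-plane, with $Q\geq0$ on semistable objects. The same holds for every $\sigma'$ near $\sigma$.

Write $W=Z\circ D_M$ with $D_M$ nilpotent. Take a small disc around a real number, and a point $\lambda_1$ in its lower half. For $\lambda$ in the disc, $Z\circ(1+\lambda D_M)(1+\lambda_1D_M)^{-1}$ is the central charge of some $\sigma'$ near $\sigma$, and $\sigma'_{\lambda_1}$ has central charge $Z_\lambda$. This extends the family across the real axis, and $Q\geq0$ persists on stable objects by openness. Finally $\Im(\dot Z_\lambda/Z_\lambda)=Q/|Z_\lambda|^2$ for real $\lambda$, so \ref{S3} applies.
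\end{proof}

Unless stated otherwise, $\sigma_\lambda$ refers to $M=\cO(1)$, so that $W=Z\circ D$.

\begin{lemma}\label{points}
Assume $\dist(\sigma,\sigma\otimes\cO(1))<1$. Then every semistable object $E$ with $Dv(E)=0$ has all its stable factors in $\cT_k$, and every $\kappa(\xi)$ is stable.
\end{lemma}

\begin{proof}
If multiplication by a linear form $h\colon A\to A(1)$ is split injective, then $A\in\cT_k$. Indeed, otherwise the support of $A$ meets $\{h=0\}$ in a point of codimension $\leq k$, which contradicts Nakayama's lemma.

Let $A$ be a stable factor of $E$. As $W(E)=0$ and $Q\geq0$ on all factors, $Q(A)=0$. The inequality $Q(A)\geq0$ also holds for all nearby central charges, so $v(A)$ and $Dv(A)$ are linearly dependent, that is, $Dv(A)=0$. Thus $A(1)$ is semistable of the same phase and mass as $A$, and every linear form $A\to A(1)$ is zero or invertible. They are not all zero, so $A\in\cT_k$.

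Now let $A\to\kappa(\xi)$ be a step of the HN filtration, and let $h$ be a unit at $\xi$. Since $\phi^-(A(1))\geq\phi^-(A)$, the composite $A(1)\to\kappa(\xi)(1)\xrightarrow{h^{-1}}\kappa(\xi)$ factors through $A$. This splits $h\colon A\to A(1)$, so $A\in\cT_k$. By the first part, all stable factors of $\kappa(\xi)$ lie in $\cT_k$. One of them is supported at $\xi$. It has no negative self-extensions and its endomorphisms form a division ring, so it is a shift of $\kappa(\xi)$.
\end{proof}

\begin{definition}
A stability condition $\sigma$ on $\cD_k$ is \emph{$\eta$-large} if $\dist(\sigma,\sigma\otimes\cO(1))\leq\frac14$ and there is a Euclidean norm on $V_k$ such that $\|v(E)\|\leq|Z(E)|$ for semistable $E$ and $\|Z\|\,\|D\|\leq\eta$.
\end{definition}

We always assume that $\eta$ is smaller than a suitable absolute constant. By \ref{S2}, applied to $|Z|^2-\|\cdot\|^2$, the closed ball of radius $\frac1{100}$ around $Z$ lifts. By \ref{S3}, $\dist(\sigma,\sigma')\leq\|Z-Z'\|$ on it, so Lemma~\ref{ray} applies to all its members. Let $\BB$ be the concentric ball of radius $\frac1{200}$. It contains $\sigma\otimes\cO(-1)$ by \ref{S1}, and its members are $2\eta$-large.

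\begin{lemma}\label{large}
For $\sigma',\sigma''\in\BB$, $\lambda\geq0$, and $\sigma'_\lambda$-semistable $E$, we have
\[
\|(1+\lambda D)v(E)\|\leq200\,|Z'_\lambda(E)|,\qquad \dist(\sigma'_\lambda,\sigma''_\lambda)\leq100\,\|Z'-Z''\|.
\]
In particular, $\sigma_\lambda$ is $200\eta$-large.
\end{lemma}

\begin{proof}
Suppose the first inequality fails for $E$ of phase $\phi$. Then there is a real linear form $g$ with $\|g\|\leq\frac1{200}$ and $g((1+\lambda D)v(E))=|Z'_\lambda(E)|$. Apply Lemma~\ref{ray} to the stability conditions with central charges $Z'-te^{i\pi\phi}g$, for $t\in[0,1]$. Along the resulting path, the imaginary part of $e^{-i\pi\phi}$ times the central charge is constant. So $E$ stays semistable by \ref{S3}, although its central charge vanishes at $t=1$. This is absurd.

The second inequality now follows from \ref{S3}. Taking $\sigma'=\sigma$ and $\sigma''=\sigma\otimes\cO(-1)$ gives $\dist(\sigma_\lambda,\sigma_\lambda\otimes\cO(1))\leq100\eta$. The required norm is $\frac1{200}\|(1+\lambda D)v\|$.
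\end{proof}

We now let $\lambda$ tend to infinity. For $\eps>0$, let $\sigma^\eps=(\cP^\eps,Z^\eps)$ be $\sigma_{1/\eps}$ with its central charge rescaled to $Z^\eps=W+\eps Z$. We call $\sigma$ \emph{rational} if $Z$ takes values in $\QQ[i]$.

\begin{proposition}\label{derivative}
Let $\sigma$ be a geometric, rational, $\eta$-large stability condition on $\cD_k$, with $k\geq3$.
\begin{enumerate}
\item There is a continuous family of stability conditions $\tau_{\theta,\eps}$ on $\cD_k$, for $0<\theta<1$ and $\eps\geq0$, whose central charge has imaginary part $\Im(e^{-i\pi\theta}Z^\eps)$ and whose heart for $\eps>0$ is $\cP^\eps(\theta,\theta+1]$. For $\tau_\theta\coloneqq\tau_{\theta,0}$ we have
\begin{equation}\label{aisle}
\cP_{\tau_\theta}(>0)=\bigcup_{\eps>0}\cP^\eps(>\theta).
\end{equation}
\item The sheaves in $\cT_k$ form a Serre subcategory of the heart $\cA_\theta$ of $\tau_\theta$.
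\item There is a geometric, $200\eta$-large stability condition $\partial\sigma=(\overline\cP,W)$ on $\cD_{k-1}$ such that $\overline\cP(\theta,\theta+1]$ is the quotient of $\cA_\theta$ by this subcategory.
\item $\partial(\sigma_\lambda)=(\partial\sigma)_\lambda$ for all rational $\lambda\geq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{points} and continuity, every $\sigma^\eps$ is geometric. When $\theta$ is fixed, we write $Z,W$ for $e^{-i\pi\theta}Z,e^{-i\pi\theta}W$ and put $y=\Im Z$. Note that $y(H^k)\neq0$.

(1) For $s>0$, consider the quadratic form
\[
Q_{\eps,s}=200^2\bigl(|Z^\eps|^2+2sQ\bigr)-\|(D+\eps)v\|^2 .
\]
For $\eps>0$ it is nonnegative on $\sigma^\eps$-stable objects, by Lemmas~\ref{ray} and~\ref{large}. On the kernel of $Z^\eps-s'y$ we have $Q=\Im(\overline ZZ^\eps)=-s'y^2$, so $Q_{\eps,s}$ is negative definite there for $0\leq s'\leq s$. By \ref{S2} and \ref{S3}, $Z^\eps-sy$ is the central charge of a stability condition $\tau_{\theta,\eps,s}$ with heart $\cP^\eps(\theta,\theta+1]$.

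On the kernel of $W-sy$ we have $Q_{0,s}=-200^2s^2y^2-\|Dv\|^2$, which is negative definite. Hence, for small $\eps$, the form $Q_{\eps,s}$ is negative definite on the kernel of $Z^{\eps'}-sy$ for all $0\leq\eps'\leq\eps$. The family therefore extends continuously to $\eps=0$, and $Q_{0,s}\geq0$ on $\tau_{\theta,0,s}$-semistable objects. The heart $\cA_\theta$ does not depend on $s$. We set $\tau_{\theta,\eps}=\tau_{\theta,\eps,1}$.

A $\tau_\theta$-stable object $E$ of phase $1$ is $\tau_{\theta,0,s}$-stable of phase $1$ for all $s>0$. Letting $s\to0$ and $s\to\infty$, we find
\begin{equation}\label{null}
W(E)\leq0,\qquad y(E)\geq0,\qquad \|Dv(E)\|\leq200\,|W(E)|.
\end{equation}
The inclusion $\subset$ in \eqref{aisle} holds by continuity. Conversely, the union increases as $\eps$ decreases, so any $E$ in it has $\phi^-_{\tau_\theta}(E)\geq0$. If equality holds, $E$ has a nonzero map to a stable object $F$ of phase $0$, and $y(F)\leq0$ by \eqref{null}. Then $F$ is $\tau_{\theta,\eps}$-stable of phase $\leq0$ for small $\eps$, a contradiction.

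(2) By \eqref{aisle}, the sheaves in $\cT_k$ lie in $\cA_\theta$. By \eqref{null}, the objects of $\cA_\theta$ with $W=0$ form a Serre subcategory, and their stable factors have $Dv=0$. Let $E$ be such an object. The set of $\theta'\in(0,1)$ with $E\in\cP_{\tau_{\theta'}}(1)$ is closed. It is also open, because the stable factors remain stable of phase $1$. So $E\in\cA_{\theta'}$ for all $\theta'$, and \eqref{aisle} gives $E\in\cP^\eps(\frac12,1]$ for small $\eps$. As $v(E)$ is a multiple of $H^k$, we get $E\in\cP^\eps(1)$. By Lemma~\ref{points}, $E$ is a sheaf in $\cT_k$.

(3) By \ref{S4}, the quotient $\overline\cA_\theta$ is a bounded heart in $\cD_{k-1}$, and we have just seen that $W$ is a stability function on it. Take first $\theta=\frac12$. Then $\tau_\theta$ is rational, so $\cA_\theta$ is noetherian \cite[Proposition~5.0.1]{AP06}. Hence $\overline\cA_\theta$ is noetherian, and $W$ has the HN property because $\Im W$ is discrete.

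For the support property, let $E\in\cA_\theta$ have semistable image. By \eqref{null} we may assume $\Im W(E)>0$. On subobjects of $E$, the function $\Im W$ takes finitely many values, while $\Re W$ and $\Re W-y$ are discrete and bounded below. For small $s$, minimizing $(1-s)\Re W+s(\Re W-y)$ with $\Im W$ fixed amounts to minimizing these two functions lexicographically. So the $\tau_{\theta,0,s}$-HN filtration of $E$ is constant for small $s$, and $W$ maps its factors to the ray $\RR_{\geq0}W(E)$. Each factor satisfies $Q_{0,s}\geq0$ for all small $s$. Letting $s\to0$ and summing gives $\|Dv(E)\|\leq200|W(E)|$.

This defines $\partial\sigma$, with $\overline\cP(\frac12,\frac32]=\overline\cA_{1/2}$. For any $\theta$, the heart $\overline\cA_\theta$ is a tilt of $\overline\cA_{1/2}$ by \eqref{aisle}, and the rotated central charge is a stability function on it. Hence $\overline\cA_\theta=\overline\cP(\theta,\theta+1]$. Together with \eqref{aisle} and Lemma~\ref{large}, this yields
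\begin{equation}\label{lipschitz}
\dist(\partial\sigma,\partial\sigma')\leq100\,\|Z-Z'\|
\end{equation}
for geometric rational $\sigma'\in\BB$. Taking $\sigma'=\sigma\otimes\cO(-1)$, we see that $\partial\sigma$ is $200\eta$-large for the norm $\frac1{200}\|Dv\|$.

Let $\zeta$ be a point of codimension $k-1$. By Lemma~\ref{points}, $\kappa(\zeta)$ is $\partial\sigma$-stable, and it has integer phase. Say $\kappa(\zeta)[j]\in\overline\cA_{1/2}$, and lift this object to an object of $\cA_{1/2}$ with no subobjects in $\cT_k$. Applying \eqref{amplitude} at a specialization $\xi$ of $\zeta$, we find that the Tor-amplitude $[1-k-j,-j]$ of $\kappa(\zeta)[j]$ lies in $[1-k,0]$. Thus $j=0$, and $\partial\sigma$ is geometric.

(4) By \eqref{lipschitz}, applied to each $\sigma_\lambda$, the map $\lambda\mapsto\partial(\sigma_\lambda)$ is uniformly continuous on bounded sets of rationals. It has the same central charges as $(\partial\sigma)_\lambda$ and the same value at $0$. We conclude by \ref{S1}.
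\end{proof}

\subsection*{From Li's stability conditions to tilt stability}

For $a\gg0$, Li's geometric stability condition on $X$ has central charge $-\int_{\PP^N}e^{-iaH}\ch(\iota_*E)$. It satisfies the support property for the norm $(\sum_j|a^jH^j\ch_{N-j}(\iota_*E)|^2)^{1/2}$ with a constant independent of $a$, and its distance to its twist by $\cO(1)$ tends to $0$ as $a\to\infty$. See \cite[Lemma~6.6]{LLL26} and \cite[Theorem~2.4]{CF26}, or \cite[Proposition~4.3]{Che26b}. So it is $O(1/a)$-large for the lattice of Hilbert polynomials. By \ref{S2} and \ref{S3}, the same holds for its deformation in which $ia$ is replaced by $b+ia$, with $b$ in a bounded set. We take $a$ and $b$ rational.

The line bundles $L^{\pm1}$ are direct summands of fixed complexes of sums of $\cO(j)$'s placed in nonpositive degrees. Hence the distance to the twist by $L$ also tends to $0$, and we may apply Lemma~\ref{ray} in $\Stab^\dagger(X)$ with $M=L$ and $\lambda=\frac12$. The proof of Lemma~\ref{large} applies without change, and by Lemma~\ref{points} skyscraper sheaves stay stable along the way. We obtain a geometric, rational, $O(1/a)$-large stability condition $\varsigma_b$ with respect to $v$.

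Fix $a$ large, and let $\Sigma_k$ be the set of stability conditions on $\cD_k$ obtained from some $\varsigma_b$ by $n-k$ operations $\partial$ and $k-2$ operations $\sigma\mapsto\sigma^\eps$ with $\eps$ rational. These operations commute by Proposition~\ref{derivative}(4). Hence $\Sigma_n\subset\Stab^\dagger(X)$, and
\begin{equation}\label{lift}
\text{each element of $\Sigma_{k-1}$ is of the form $\partial\sigma$, with $\sigma^\eps\in\Sigma_k$ for all rational $\eps>0$.}
\end{equation}

The central charge of $\partial^{n-2}\varsigma_b$ sends $e^{tH}$ to $-P(t-b-ia)$, where $P$ is a fixed rational quadratic polynomial with positive leading coefficient. We complete the square. For each rational $\beta\in[-1,0)$, this shows that $\Sigma_2$ contains a stability condition whose central charge has imaginary part a positive multiple of $\deg_\beta$ and whose phases are ordered by $\nu_\beta$, where
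\[
\deg_\beta=v_1-\beta v_0,\qquad \nu_\beta=\frac{v_2-\frac12(\alpha^2+\beta^2)v_0}{\deg_\beta}.
\]
Here $\alpha^2=a^2+O(1)$ does not depend on $\beta$, and we may assume $\alpha^2\geq2$. Denote its slicing by $\cP_\beta$. We also define $\cP_1(\phi)=\cP_{-1}(2-\phi)^\vee[2]$, using the derived dual. This is a geometric stability condition of the same form, with $\beta=1$.

Let $\mu=v_1/v_0$, with $\mu=+\infty$ on torsion sheaves. Let $\Coh^\beta\subset\cD_2$ be the usual tilted heart, generated by the sheaves with $\mu^->\beta$ and the shifts $F[1]$ of sheaves with $\mu^+\leq\beta$.

\begin{lemma}\label{tilt}
We have $\cP_\beta(0,1]=\Coh^\beta$, and $\cO$ is $\cP_\beta$-stable.
\end{lemma}

\begin{proof}
We follow \cite[Section~10]{Bri08}. By \eqref{amplitude}, a stable object of $\cP_\beta(0,1]$ other than a residue field is locally a complex of free modules in degrees $-1,0$. So the heart is a tilt of the standard one. Since $\deg_\beta\geq0$ on it, the torsion-free class has $\mu^+\leq\beta$ and the torsion class has $\mu^-\geq\beta$. A sheaf of slope $\beta$ in the torsion class would be an object of the finite length category $\cP_\beta(1)$ mapping onto infinitely many $\kappa(\xi)$, which is impossible. Thus $\cP_\beta$ is tilt stability, for which line bundles are stable \cite[Corollary~3.11]{BMS16}.
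\end{proof}

\begin{lemma}\label{Ostable}
If $\cO$ is $\partial\sigma$-stable of phase $\theta\in(0,1)$, then for small $\eps$ it is $\sigma^\eps$-stable, of a phase $\theta_\eps$ tending to $\theta$.
\end{lemma}

\begin{proof}
The image of $\cO[1]$ in $\overline\cA_\theta$ is simple, and $\Hom^{\leq0}(\cO[1],\kappa(\xi))=\Hom^{\leq0}(\kappa(\xi),\cO[1])=0$. So $\cO[1]$ is a simple object of $\cA_\theta$, and it is $\tau_\theta$-stable of phase $1$. Let $\pi\theta_\eps$ be the argument of $Z^\eps(\cO)$. By openness, $\cO[1]$ is $\tau_{\theta_\eps,\eps}$-stable of phase $1$, hence simple in $\cP^\eps(\theta_\eps,\theta_\eps+1]$.
\end{proof}

The next result bounds the sections of a tilt-semistable object in terms of $\ch_{\leq2}$ alone.

\begin{proposition}\label{sections}
Consider an element of $\Sigma_k$ for which $\cO$ is stable of phase in $(0,1)$, for instance $\cP_\beta$ with $\beta<0$. For each $\psi<1$ there is $C$ such that $\hom(\cO,K)\leq C\,m(K)$ for all $K\in\cP(\leq\psi)$.
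\end{proposition}

\begin{proof}
For $k=n$ this is \ref{S5}. By descending induction, \eqref{lift} and Lemma~\ref{Ostable}, we may assume the statement for $\sigma^\eps$ with $\eps$ small, and must prove it for $\partial\sigma$. Let $\phi_0$ be the phase of $\cO$. We may assume $\psi\geq\phi_0$ and $K\in\overline\cP[\phi_0,\psi]$. Fix $\theta\in(0,\phi_0)$. As in Lemma~\ref{Ostable}, $\cO\in\cA_\theta$. Fix a small rational $\eps$ with $\dist(\tau_{\theta,\eps},\tau_\theta)<\phi^-_{\tau_\theta}(\cO)$.

Given $p$ linearly independent maps $\cO\to K$, let $I$ be the image of $\cO^p\to K$ in $\overline\cA_\theta$. Its phases lie in $[\phi_0,\psi]$, so $m(I)\leq C\Im(e^{-i\pi\theta}W(I))\leq C\,m(K)$. Lift $I$ to a quotient $\widetilde I$ of $\cO^p$ in $\cA_\theta$ with no subobjects in $\cT_k$.

We have $\phi^-_{\tau_\theta}(\widetilde I)\geq\phi^-_{\tau_\theta}(\cO)$, so $\widetilde I\in\cP^\eps(>\theta)$. The truncation of $\widetilde I$ in $\cP_{\tau_\psi}(>0)$ is a subobject in $\cA_\theta$ that vanishes in $\cD_{k-1}$, so it is zero. By \eqref{aisle}, $\widetilde I\in\cP^\eps(\theta,\psi]$. Therefore
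\[
p\leq\hom(\cO,\widetilde I)\leq C\,m_{\sigma^\eps}(\widetilde I)\leq C\Im Z^\eps(\widetilde I)\leq C\,m(I).
\]
The last step holds because $\Im Z^\eps$ vanishes on $H^k$, and so factors through $V_{k-1}$.
\end{proof}

\subsection*{Sheaves with small Chern classes}

Let $F$ be a torsion-free sheaf on $X$ or on a smooth linear section of dimension at least two. Let its slope HN factors have ranks $r_i$ and slopes $\mu_i$, and put
\[
e(F)=\sum_i r_i\mu_i^2-v_2(F),
\]
where $v_i$ is again the degree of $\ch_i$ divided by $\deg X$. The Bogomolov inequality and the Hodge index theorem give $v_2\leq r\mu^2/2$ for a slope semistable sheaf of rank $r$. Hence $e(F)\geq\frac12\sum r_i\mu_i^2$.

\begin{lemma}\label{gap}
Let $S$ be a simply connected smooth polarized surface. There is $\delta_0>0$ such that every slope stable sheaf $A$ with $e(A)<\delta_0\rk A$ is isomorphic to $\cO_S$. The constant can be chosen uniformly in a compact family of such surfaces.
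\end{lemma}

\begin{proof}
We have $e(A^{\vee\vee})\leq e(A)$, and $e\geq1/H^2$ on nontrivial ideal sheaves of points. So we may assume that $A$ is locally free. Write $r=\rk A$ and $e=e(A)$. By \cite{Don85}, $A^\vee$ has a Hermitian--Einstein metric. Let $\Omega$ be its curvature. In the Hilbert--Schmidt norm, the Chern--Weil formula gives $\|\Omega\|_{L^2}^2\leq Ce$.

\smallskip\noindent\textbf{Claim:} There is a smooth bundle map $g\colon\underline\CC^r\to A^\vee$, of operator norm $\leq1$, with $\|\nabla g\|_{L^2}^2+\|1-gg^*\|_{L^2}^2\leq Ce$.

\smallskip
Cover $S$ by finitely many coordinate balls $U_i$. For $x\in \overline U_i$, choose a path $\gamma_i(x)$ from a base point to $x$, depending smoothly on $x$. Parallel transport of a fixed unitary frame gives unitary frames $g_i$ on $U_i$. As $S$ is compact and simply connected, the loops formed by $\gamma_i(x)$ and $\gamma_j(x)$ bound discs $u_{ijx}\colon[0,1]^2\to S$ with a common Lipschitz constant. The variation formula for parallel transport gives
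\[
|\nabla g_i|(x)\leq C\int_{[0,1]}|\Omega|\circ\gamma_i(x),\qquad |g_i-g_j|(x)\leq C\int_{[0,1]^2}|\Omega|\circ u_{ijx}.
\]
Now move all these data by a family of diffeomorphisms $\varphi_t$ of $S$, parametrized by a ball, such that $t\mapsto\varphi_t(z)$ is a submersion for each $z$. Then $\int|\Omega|^2(\varphi_t(z))\,dt\leq Ce$, uniformly in $z$. By Cauchy--Schwarz and Fubini, for some $t$ the squared $L^2$-norms of all $\nabla g_i$ and $g_i-g_j$ are at most $Ce$. Averaging the $g_i$ with a partition of unity proves the claim.

\smallskip
Let $s_1,\dots,s_p$ be an orthonormal basis of $H^0(A^\vee\otimes K_S)$. The mean curvature of this bundle is bounded in operator norm. So the Bochner formula and the mean value inequality give $|s(x)|\leq C\|s\|_{L^2}$ for holomorphic sections $s$. Equivalently, $\sum s_j(x)s_j(x)^*\leq C$ as operators. For the smooth sections $t_j=g^*s_j$ of $K_S^{\oplus r}$, we deduce
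\[
\sum\|\overline\partial t_j\|^2\leq Ce,\qquad \sum\|t_j\|^2\geq p-C\sqrt{re}.
\]
Let $\Pi$ be the orthogonal projection onto $H^0(K_S)^{\oplus r}$. Then $\|t_j-\Pi t_j\|\leq C\|\overline\partial t_j\|$. Also $\sum\|\Pi t_j\|^2\leq rp_g$, because $\Pi g^*$ is a contraction of rank at most $rp_g$. Hence $h^2(A)=p\leq rp_g+C\sqrt{re}$.

The Bogomolov inequality and the Hodge index theorem give $|c_1(A)K_S|\leq C\sqrt{re}$. So Riemann--Roch yields $\chi(A)\geq r(1+p_g)-C\sqrt{re}$, and $h^0(A)>0$ if $\delta_0$ is small. By symmetry $h^0(A^\vee)>0$. Stability now forces $A\simeq\cO_S$. All the constants are locally uniform in $S$.
\end{proof}

Write $\mathrm{s}(F)$ for the rank of the subsheaf of $F$ generated by global sections.

\begin{lemma}\label{surface}
Let $F$ be torsion-free on $X$, of rank $r$, and put $e=e(F)$. For a general linear section $S$ of dimension two, the numbers
\[
h^0(F_S(-1)),\quad h^1(F_S(-1)),\quad h^1(F_S),\quad |h^0(F_S)-r|,\quad r-\mathrm{s}(F_S)
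\]
are all at most $Ce$.
\end{lemma}

\begin{proof}
Let $A$ be slope semistable of rank $r$ and slope $\mu$, and let $(r_i,\mu_i)$ be the HN type of its restriction to a general hyperplane section. Langer's restriction theorem \cite[Theorem~3.1]{Lan04}, in characteristic zero and combined with the Hodge index theorem, gives
\begin{equation}\label{langer}
\sum r_i(\mu_i-\mu)^2\leq r\mu^2-2v_2(A)\leq 2e(A).
\end{equation}
Iterating, we find a filtration of $F_S$ by slope stable sheaves $A$ with $\sum e(A)\leq3^{n-2}e$.

The five numbers in the statement are constant on a Zariski open set of surfaces, so we may take $S$ in a fixed compact family. By the Lefschetz theorem, $S$ is simply connected. By Lemma~\ref{gap}, each factor $A\not\simeq\cO_S$ has $\rk A\leq Ce(A)$. For bounded $j$ and a general hyperplane section $\Gamma\subset S$, \eqref{langer} then gives
\[
h^0(A(j))\leq\sum_{i\geq0}h^0(A_\Gamma(j-i))\leq Ce(A),
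\]
and likewise for $A^\vee$. By Serre duality and Riemann--Roch, all cohomology groups of $A$ and $A(-1)$ have dimension at most $Ce(A)$.

The groups $H^0(\cO_S(-1))$, $H^1(\cO_S(-1))$ and $H^1(\cO_S)$ vanish. This bounds the first three numbers and shows $h^0(F_S)\leq r+Ce$. At least $r-Ce$ factors are $\cO_S$. At each of them, either the section $1$ lifts to the corresponding step of the filtration, or $h^1$ drops by one. The second case occurs at most $Ce$ times, and the lifted sections are generically independent.
\end{proof}

Sections of $F_S$ need not extend to $X$. For example, take the kernel of $H^0(\cO(j))\otimes\cO\to\cO(j)$, with $n\geq3$ and $j\gg0$. The next lemma describes the obstruction. For $K\in\cD_2$, let $|K|$ be the sum of $v_0+|v_1|$ over the slope HN factors of the cohomology sheaves of $K$, including the torsion factors.

\begin{lemma}\label{radon}
Let $n\geq3$, and let $F$ be reflexive of rank $r$, with $e=e(F)$. There are a triangle $U\to\cO^r\to K$ in $\cD_2$, with $U$ a sheaf and $|K|\leq Ce$, and a map $U\to F$ of generic rank at least $r-Ce$.
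\end{lemma}

\begin{proof}
Let $\widetilde X$ be the blowup of the finite base locus of a general linear projection $X\dashrightarrow\PP^{n-1}$. The induced map $f\colon\widetilde X\to\PP^{n-1}$ is flat. The exceptional divisor over a base point $x$ is a section of $f$, and restriction to it gives a map $f_*F_{\widetilde X}\to F|_x\otimes\cO$. Let $K_0$ be its cone. We define the triangle by pulling back along $f$; the base locus can be ignored in $\cD_2$. The map $U=f^*f_*F_{\widetilde X}\to F$ is the counit.

The preimage of a general line $\PP^1\subset\PP^{n-1}$ is a divisor of type $(1,1)$ in $S\times\PP^1$, where $S$ is a general linear section and $x$ is a general point of $S$. So $U_0=(f_*F_{\widetilde X})|_{\PP^1}$ fits into an exact sequence
\[
0\to H^0(F_S(-1))\otimes\cO(-1)\to H^0(F_S)\otimes\cO\to U_0\to H^1(F_S(-1))\otimes\cO(-1)\to H^1(F_S)\otimes\cO .
\]
In particular, $U\to F$ has rank at least $\mathrm{s}(F_S)\geq r-Ce$.

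On $\PP^1$, the size $|A|$ is comparable to $\sum_ih^i(A)+h^i(A(-1))$, which is subadditive in triangles. The kernel of a map $\cO(-1)^p\to\cO^{p'}$ has size at most $2p$. So by Lemma~\ref{surface}, the cone of $H^0(F_S)\otimes\cO\to U_0$ has size at most $Ce$. The same holds for the cone of the evaluation map $H^0(F_S)\otimes\cO\to F|_x\otimes\cO$. Hence $\bigl|K_0|_{\PP^1}\bigr|\leq Ce$. Restricting the HN filtrations of the cohomology sheaves of $K$ to a general hyperplane section of $S$, which is finite over $\PP^1$, we get $|K|\leq Ce$.
\end{proof}

Put $w=\nu_1(\cO[1])=\frac12(\alpha^2+1)$. For $\delta>0$, let $\cN_\delta=\cP_1(\leq\psi)$, where $\psi\in(0,1)$ is the phase corresponding to $\nu_1=w+\delta$. By Lemma~\ref{tilt}, $\cO[1]\in\cN_\delta$. If $B\in\cN_\delta$, then $\cH^{-1}(B)[1]\in\cN_\delta$. Moreover, $\cH^{-1}(B)$ is reflexive in $\cD_2$, since its shift has no subobjects $\kappa(\xi)$.

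\begin{proposition}\label{key}
There is $\delta>0$ such that every reflexive sheaf $F$ with $F[1]\in\cN_\delta$ and $\mu(F)\geq-\delta$ satisfies $\mathrm{s}(F)\geq\frac14\rk F$.
\end{proposition}

\begin{proof}
We will first choose a small rational $\gamma>0$, and then $\delta$. In this proof $C$ depends on neither, and $C_\gamma$ depends only on $\gamma$. We argue by induction on $r=\rk F$, and put $q=\delta r$.

For each step $F'$ of the slope HN filtration, $F'[1]$ is a subobject of $F[1]$ in $\Coh^1$. Hence
\[
v_2(F')\geq(w+\delta)v_1(F')-\delta\rk F'.
\]
For the first step, this inequality, the Bogomolov inequality and $\mu^+(F)\leq1$ give
\begin{equation}\label{slope}
\mu^+(F)\leq\delta\qquad\text{whenever }F[1]\in\cN_\delta .
\end{equation}
As $\mu(F)\geq-\delta$, we get $\sum r_i|\mu_i|\leq3q$. So the step $F'$ formed by the slopes $\geq-1$ has rank $r'\geq r-3q$ and $e(F')\leq Cq$. If $n=2$, we conclude by Lemma~\ref{surface}. Otherwise, Lemma~\ref{radon} gives $U\to\cO^{r'}\to K$ with $|K|\leq Cq$, and a map $U\to F$ of rank at least $r-Cq$.

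\smallskip\noindent\emph{Step 1: truncating $K$.} The sheaf $\cH^0(K)$ is globally generated, so $K\in\cP_{-\gamma}(0,2]$. Let $K'\to K\to K''$ be its truncation for $\cP_{-\gamma}$ at the phase $\psi'\in(0,1)$ where $\nu_{-\gamma}=1/\gamma$. The zeroth cohomology objects of $K'$ and $K''$ in $\Coh^{-\gamma}$ have $\deg_{-\gamma}\leq Cq$. We apply Proposition~\ref{sections} to the part of $K''$ of phase at least that of $\cO$, and obtain
\begin{equation}\label{Kpp}
\hom(\cO,K'')\leq C_\gamma\, q .
\end{equation}
The last slope HN factor of $\cH^0(K')$ has $\nu_{-\gamma}>1/\gamma$, so the Bogomolov inequality gives $\mu^-(\cH^0(K'))>2$. In particular, $K'\in\cP_1(>0)$ and $\rk\cH^0(K')\leq Cq$. Also $\cH^{-1}(K')\subset\cH^{-1}(K)$ has rank at most $Cq$. It follows that the zeroth cohomology object of $K'$ in $\Coh^1$ has $\deg_1\leq Cq$.

Let $K_1\to K'\to B$ be the truncation for $\cP_1$ at $\psi$. Then $B\in\Coh^1\cap\,\cN_\delta$ and $\deg_1(B)\leq Cq$. The slopes of $\cH^0(B)$ exceed $2$, and those of $\cH^{-1}(B)$ are at most $\delta$ by \eqref{slope}. Hence $|B|\leq Cq$. Since $\nu_1(B)\leq w+\delta$, we also have $v_2(B)\leq Cq$.

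\smallskip\noindent\emph{Step 2: $v_1(B)\leq C\gamma q$.} We have $K_1[1]\in\cP_1(>1)\subset\cP_{-\gamma}(>1)$, so $B\in\cP_{-\gamma}(>\psi')$. Let $B_+\subset\cH^{-1}(B)$ be the part with slopes $>-\gamma$. Then $B_0=B/B_+[1]$ is the zeroth cohomology object of $B$ in $\Coh^{-\gamma}$, and all its HN factors have $\nu_{-\gamma}>1/\gamma$. By the Bogomolov inequality, $v_2(B_0)=v_2(B)+v_2(B_+)\leq Cq$. Therefore $\deg_{-\gamma}(B)\leq\deg_{-\gamma}(B_0)\leq C\gamma q$. As $|v_0(B)|\leq Cq$, the claim follows.

\smallskip\noindent\emph{Step 3: $\hom(\cO,B)<r/2$.} Otherwise, choose $p=\lceil r/2\rceil$ linearly independent maps, and let $G$ be the sheaf $\cH^{-1}$ of the cone of $\cO^p\to B$. This cone lies in $\cN_\delta$, hence so does $G[1]$. There is an exact sequence
\[
0\to\cH^{-1}(B)\to G\to\cO^p\to\cH^0(B),
\]
and quotients of $\cH^0(B)$ have $v_1\geq0$. So $|\rk G-p|\leq Cq$ and $v_1(G)\geq-v_1(B)\geq-C\gamma\delta r$.

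Since $B\neq0$, we have $1/H^n\leq\deg_1(B)\leq C\delta r$, so $r$ is large if $\delta$ is small. Thus $r/3\leq\rk G<r$. We fix $\gamma$ so small that the bound on $v_1(G)$ gives $\mu(G)\geq-\delta$. By induction, $\mathrm{s}(G)\geq r/12$. But the $p$ maps are independent, so every section of $G$ lies in $\cH^{-1}(B)$, which has rank at most $C\delta r$. This is a contradiction for small $\delta$.

\smallskip\noindent\emph{Step 4: constructing sections.} Let $K_2$ be the cone of $K_1\to K$. It is an extension of $K''$ by $B$, and $\rk\cH^{-1}(K_2)\leq Cq$. Let $U'$ be the fiber of $\cO^{r'}\to K_2$. There is a triangle $U\to U'\to K_1$, and $\Hom(K_1,F[1])=0$ because $F[1]\in\cN_\delta$. So $U\to F$ extends to a map $U'\to F$.

By \eqref{Kpp} and Step 3, a trivial subbundle of $\cO^{r'}$ of rank at least $r/2-C_\gamma q$ maps to zero in $K_2$, and so lifts to $U'$. At the generic point, $\cH^0(U')$ has dimension at most $r+Cq$, and it maps to $F$ with rank at least $r-Cq$. Hence the trivial subbundle maps to $F$ with rank at least $r/2-C_\gamma\delta r$. This is at least $r/4$ for small $\delta$. Since $F$ is reflexive, maps $\cO\to F$ in $\cD_2$ are global sections.
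\end{proof}

\subsection*{Separating the structure sheaf}

For a geometric stability condition on $\cD_k$, an object $E\in\cP(>0)$ has $\Hom^{<0}(E,\kappa(\xi))=0$ for all $\xi$. So it has no cohomology sheaves in positive degrees, and $\Hom(E,\cO)=\Hom(\cH^0(E),\cO)$. This group does not change when we pass from $\cD_k$ to $\cD_{k-1}$, for $k\geq3$.

\begin{proposition}\label{separate}
For $2\leq k\leq n$, there are an element of $\Sigma_k$ for which $\cO$ is stable of phase $\theta\in(0,1)$, a constant $c>0$, and a linear form $x$ on $V_k$ with $x(\cO)<0$, such that $x(E)\geq0$ for all $E\in\cP(\theta-c,\theta+c)$ with $\Hom(E,\cO)=0$.
\end{proposition}

\begin{proof}
We may always shrink $c$ so that $(\theta-c,\theta+c)\subset(0,1)$.

For $k=2$, take $\cP_{-1}$ and $x=v_1-\delta v_0$, with $\delta$ as in Proposition~\ref{key}. The sheaf $\cH^0(E)^{\vee\vee}$ is obtained from $E$ by taking a quotient in $\Coh^{-1}$ and extending by residue fields. So its phases exceed $\theta-c$. For small $c$, its dual $F$ therefore has $F[1]\in\cN_\delta$, and so does the maximal destabilizing subsheaf of $F$. As $H^0(F)=0$, Proposition~\ref{key} gives $\mu^-(\cH^0(E))>\delta$. Since $\mu^+(\cH^{-1}(E))\leq-1$, we get $x(E)\geq0$.

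Now suppose the statement holds for $\partial\sigma$ as in \eqref{lift}, with data $\theta,c,x$. We prove it for $\sigma^\eps$ with $\eps$ small. By Lemma~\ref{Ostable}, $\cO$ is stable of phase $\theta_\eps$. Let $E\in\cP^\eps(\theta_\eps-\eps,\theta_\eps+\eps)$ with $\Hom(E,\cO)=0$, and write $\tau=\tau_\theta$. Below, $o(1)$ tends to $0$ with $\eps$, uniformly in $E$.

Since $\tau_{\theta_\eps\pm\eps,\eps}\to\tau$, all $\tau$-phases of $E$ are $o(1)$. Let $\overline E$ be the image of $E$ in $\cD_{k-1}$, and let $E_1\to\overline E\to E_0$ be its truncation with $E_1\in\overline\cP(\geq\theta+c)$. By \eqref{aisle}, $E_0\in\overline\cP(\theta-c,\theta+c)$. Also $\Hom(E_0,\cO)\subset\Hom(\overline E,\cO)=0$. So $x(E_0)\geq0$.

Fix $\theta'<\theta$ with $\dist(\tau_{\theta'},\tau)<\frac12$. Then $E\in\cP_{\tau_{\theta'}}(<1)$, so $E_1\in\overline\cP[\theta+c,\theta'+1]$. Thus $E_1$ is a subobject of the image of $\cH^0_{\cA_\theta}(E)$, and its phases stay away from $\theta$ and $\theta+1$. Hence
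\[
m(E_1)\leq C\Im Z_\tau\bigl(\cH^0_{\cA_\theta}(E)\bigr)=o(1)\,m_\tau(E).
\]
This gives $x(E)\geq-o(1)\,m_\tau(E)$, whereas $\Re Z_\tau(E)\geq\frac12m_\tau(E)$. Fix $t>0$ such that $x+t\Re Z_\tau$ is still negative on $\cO$. This linear form has the required property for small $\eps$.
\end{proof}

From now on we work in $\Stab^\dagger(X)$. We call a stable object \emph{heavy} if it is not a shift of $\cO$.

\begin{lemma}\label{count}
Fix $\sigma\in\Stab^\dagger(X)$. Let $E$ be an iterated extension of $p$ copies of $\cO$ and of other objects of total mass $m_0$. If $\Hom(\cO,E)=0$ or $\Hom(E,\cO)=0$, then $p\leq Cm_0$.
\end{lemma}

\begin{proof}
Follow the function $h^0-h^1$ along the filtration. Since $H^1(\cO)=0$, it increases by $1$ at each factor $\cO$. By \ref{S5}, it changes by at most $C\,m(A)$ at any other factor $A$. So $\hom(\cO,E)\geq p-Cm_0$. The other case is symmetric, using Serre duality.
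\end{proof}

\begin{definition}
A real linear form $x_0$ on $\Knum(X)$ \emph{exposes} $\cO$ for $\sigma$ if $\cO$ is stable of integer phase, $x_0(\cO)=0$, and there is $c>0$ such that $x_0(E)\geq c|Z(E)|$ for all heavy $E$ with $|\phi(E)|<c$.
\end{definition}

\begin{lemma}\label{expose}
There are $\sigma\in\Stab^\dagger(X)$, with $\cO$ of phase $0$ and mass $1$, and a form $x_0$ that exposes $\cO$.
\end{lemma}

\begin{proof}
Take Proposition~\ref{separate} with $k=n$, and rotate and rescale $\sigma$. Put $x_0=x-x(\cO)\Re Z$. Then $x_0(\cO)=0$, and there is $c_1>0$ with $x_0(E)\geq c_1m(E)$ for all $E\in\cP(-c,c)$ with $\Hom(E,\cO)=0$. This covers the heavy objects of phase in $[0,c)$.

We work in the heart $\cP(-\frac12,\frac12]$. The subobjects of $\cO$ that lie in $\cP(-c,0]$ have finitely many classes. As $\cO$ is stable, after shrinking $c$ every nonzero map from $\cP(-c,c)$ to $\cO$ is surjective.

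Let $E$ be stable of phase in $(-c',0)$, with $c'\ll c$. Put $E_0=E$. As long as there is a nonzero map $E_i\to\cO$, let $E_{i+1}$ be the part of its kernel of phase $>-c$. Each step lowers $\Re Z$ by at least $1$, so the process stops at some $E_p\in\cP(-c,0)$. The discarded parts of the kernels have phases in $(-\frac12,-c]$, and their total $|\Im Z|$ is at most $|\Im Z(E)|$. So their total mass $m_0$ is at most $Cc'|Z(E)|$.

Since $\Hom(\cO,E)=0$, Lemma~\ref{count} gives $|Z(E)|\leq p+m(E_p)+m_0\leq C(m(E_p)+m_0)$. For small $c'$, we conclude that $x_0(E)\geq c_1m(E_p)-Cm_0\geq c_2|Z(E)|$ for some $c_2>0$.
\end{proof}

\begin{lemma}\label{real}
Suppose $x_0$ exposes $\cO$ for $\sigma$, and put $Z_0=x_0+i\Im Z$. Then the path $Z_t=(1-t)Z_0+tZ$, for $0<t\leq1$, lifts with constant heart, and its heavy objects satisfy $\|[E]\|\leq C|Z_t(E)|$ with $C$ independent of $t$. If $x'$ is close to $x_0$ and $x'(\cO)/Z(\cO)>0$, then the segment from $Z$ to $x'+i\Im Z$ also lifts.
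\end{lemma}

\begin{proof}
By \ref{S3}, the heart $\cA$ is constant as long as the lift exists. Let $E\in\cA$ be heavy for $Z_t$. If $\Im Z(E)=0$, then $E$ is $\sigma$-stable and the bound is clear. Otherwise $E$ has no subobject of phase $1$.

Let $E_+$ and $E_-$ be the subobject and the quotient of $E$ formed by the $\sigma$-phases $>1-c$ and $<c$, respectively. Their stable factors are heavy, so $\mp\Re Z_t(E_\pm)\geq c\,m_\sigma(E_\pm)$. On the other hand, the stability of $E$ gives $\mp\Re Z_t(E_\pm)\leq|Z_t(E)|$. The remaining factors have mass at most $C\Im Z(E)$. Hence $\|[E]\|\leq C\,m_\sigma(E)\leq C|Z_t(E)|$.

As $Z_t(\cO)\neq0$, the support property is uniform on compact subsets of $(0,1]$. So the lift exists throughout. The same argument applies to $x'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $\sigma$ and $x_0$ from Lemma~\ref{expose}, and put $Z_0=x_0+i\Im Z$ and $\ell=\Re Z-x_0$. For small $t$, Lemma~\ref{real} gives the family $\sigma_{t,0}$, with properties (1) and (2).

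Suppose the family has been constructed for $0\leq\vartheta\leq R$. We extend it to $R+\frac14$; negative $\vartheta$ is treated in the same way. Fix $t_0$ small. By (2) and \ref{S3}, all $\sigma_{t,R}$ with $t\leq t_0$ are within distance $\frac1{100}$ of $\sigma'=\sigma_{t_0,R}$, and $|Z'-Z_0|\leq\frac1{100}|Z'|$ on the heavy objects of $\sigma'$.

Consider any stability condition within distance $\frac13$ of $\sigma'$ for which $\cO$ is stable, and let $E$ be heavy for it. The $\sigma'$-stable factors of $E$ have phases in an interval of length $\frac23$. So they consist of $p$ copies of a single shift $\cO[j]$, together with heavy objects of total mass $m_0\leq C|Z_0(E)|$. One of $\Hom(\cO[j],E)$ and $\Hom(E,\cO[j])$ vanishes, so Lemma~\ref{count} gives
\begin{equation}\label{apriori}
\|[E]\|\leq C(p+m_0)\leq C|Z_0(E)|.
\end{equation}

Now take $t\ll t_0$, and lift the arc $R\leq\vartheta\leq R+\frac14$ as far as possible. As long as \eqref{apriori} holds, the phase of $\cO$ moves at unit speed and the phases of heavy objects move at speed $O(t)$. So the distance to $\sigma'$ stays below $\frac13$. Heavy objects have larger mass than $\cO$, so $\cO$ cannot become strictly semistable. Hence \eqref{apriori} holds throughout, the support property is uniform, and the whole arc lifts. This proves (1) and (2).

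It remains to treat the quotient category. The object $\cO[1]$ is simple in the common heart $\cA$ of the $\sigma_{t,0}$. By \ref{S4} we obtain a heart in $\Db(X)/\langle\cO\rangle$, on which $Z_0$ is a stability function.

Fix $E\in\cA$. For a subobject $A\subset E$, the part of $A$ of $\sigma$-phase $\geq c$ has mass at most $C\,m_\sigma(E)$, and $\Re Z_t\geq0$ on the rest. So $\Re Z_t(A)\geq-C\,m_\sigma(E)$, and the mass of $E$ stays bounded as $t\to0$. The part of $E$ of phase $1$ does not depend on $t$, and by (2) the other HN factors have finitely many possible classes. Hence the HN filtration of $E$ is constant for small $t$. After merging factors with the same limiting phase, its image is an HN filtration for $Z_0$. Applying (2) to these factors gives the support property.
\end{proof}

\section*{Proof of Corollary~\ref{cor}}

We deduce part (1) from a more general statement.

\begin{proposition}\label{monodromy}
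Let $X$ be as in Theorem~\ref{main}. Let $T$ be an autoequivalence with $T(\cO)\simeq\cO[-j]$ and $T(E)\simeq E$ in $\Db(X)/\langle\cO\rangle$ for all $E$. Then, for small $t$, the stability condition $T\sigma_{t,0}$ is joined to $\sigma_{t,j}$ by a path with constant heart. In particular, $T$ preserves $\Stab^\dagger(X)$.
\end{proposition}

\begin{proof}
For an integer $i$, the form $x_0$ exposes $\cO$ for $\sigma_{t,i}$ when $t$ is small, by Theorem~\ref{main}(2). The heart $\cA_i$ of $\sigma_{t,i}$ does not depend on $t$, and $\cO[1-i]$ is simple in it. We claim that all $\cA_i$ induce the same t-structure on $\Db(X)/\langle\cO\rangle$.

Let $E\in\cA_i$. As at the end of the previous proof, its phases stay above some $c_E>0$ as $t\to0$. Follow the arc of radius $t$ from $\vartheta=i$ to $\vartheta=i'$. Start with the stable factors of $E$, and replace a factor by its stable factors whenever it becomes strictly semistable. The total mass stays bounded, so this happens finitely often. By Theorem~\ref{main}(2), the phases of heavy factors drift by $O(t)$ in total. For small $t$, the object $E$ is therefore an iterated extension of shifts of $\cO$ and of objects of positive $\sigma_{t,i'}$-phase. Exchanging $i$ and $i'$, we see that the two aisles agree in the quotient, as claimed.

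A t-structure that descends in this way is determined by the induced t-structures on $\langle\cO\rangle$ and on the quotient. Indeed, $E$ lies in the aisle if and only if its image does and $E$ has no nonzero map to a shift of $\cO$ of positive degree. Hence $T\cA_0=\cA_j$.

The central charge of $T\sigma_{t,0}$ is $Z_0+t\,\ell\circ T^{-1}$, and it takes the value $(-1)^jt$ on $\cO$. We conclude by Lemma~\ref{real}, applied to a fixed $\sigma_{t_0,j}$ with $x'=x_0+t\,\ell\circ T^{-1}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(1) The spherical twist \cite{ST01} and the $\PP$-twist \cite{HT06} satisfy the hypotheses of Proposition~\ref{monodromy}, with $j=n-1$ and $j=n$ respectively.

(2) Assume first that $X$ is simply connected. The stability condition of Lemma~\ref{expose} is a rotation of a geometric one, and skyscraper sheaves $\cO_z$ lie in its heart, with $\Im Z_0(\cO_z)>0$. Suppose that, for small $t$, $\cO_z$ is semistable along the whole arc $0\leq\vartheta\leq1$. Then its phase stays in $(0,1)$, while that of $\cO$ reaches $1$. This contradicts $\Hom(\cO,\cO_z)\neq0$.

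In general, apply this to the universal cover, with an embedding that is equivariant for the deck group. Li's stability condition is then invariant, since the connected group $\mathrm{PGL}_{N+1}$ fixes the stability conditions on $\PP^N$ \cite[Theorem~3.5.1]{Pol07}. The $\sigma_{t,\vartheta}$ are obtained from it by lifting paths of invariant central charges, so they are invariant too. By \cite[Theorem~1.1]{MMS09}, they induce stability conditions on $X$ for which an object is semistable exactly when its pullback is. The pullback of a skyscraper sheaf is a sum of skyscraper sheaves, so one of these stability conditions is not geometric.

(3) If $\cO$ is exceptional, then $\cO^\perp\simeq\Db(X)/\langle\cO\rangle$.
\end{proof}

\end{document}
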